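\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\s}{\mathrm{s}}
\newcommand{\cc}{\mathrm{c}}
\newcommand{\uu}{\mathrm{u}}
\newcommand{\cs}{\mathrm{cs}}
\newcommand{\cu}{\mathrm{cu}}
\newcommand{\Lie}{\mathcal L}
\newcommand{\wtwo}{{\textstyle\bigwedge^2}}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

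\title[$C^r$-density of nonzero center exponents]{Nonzero exponents are $C^r$-dense among partially hyperbolic diffeomorphisms with one-dimensional center}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider volume-preserving partially hyperbolic diffeomorphisms with one-dimensional center, a class that contains all the volume-preserving partially hyperbolic diffeomorphisms of closed $3$-manifolds. For every $2\le r\le\infty$ we prove that a $C^1$-open and $C^r$-dense set of them is nonuniformly hyperbolic and Bernoulli. The proof shows that the integrated center exponent is continuously differentiable along smooth families, however irregular the invariant bundles are, and that at a critical point the center Jacobian is cohomologous to a constant.
\end{abstract}

\maketitle

\section{Introduction}

A diffeomorphism $f$ of a closed manifold $M$ is \emph{partially hyperbolic} when its derivative leaves invariant a splitting
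\[ TM=E^{\s}\oplus E^{\cc}\oplus E^{\uu} \]
in which $E^{\s}$ is uniformly contracted, $E^{\uu}$ is uniformly expanded, and the \emph{center bundle} $E^{\cc}$ has intermediate rates. We study those that preserve a smooth volume $\mu$. Our main interest is the case $\dim E^{\cc}=1$, which is the setting of the three-dimensional theory.

In dimension three the topology of these maps is now well understood. Barthelm\'e, Fenley, Frankel and Potrie \cite{BFFP} proved that on a hyperbolic manifold every dynamically coherent example has an iterate that moves points along the orbits of a topological Anosov flow. Fenley and Potrie \cite{FP} went on to classify the transitive examples in terms of Anosov flows, and deduced that the conservative $C^2$ ones are ergodic unless $\pi_1(M)$ is virtually solvable.

These theorems describe $f$ up to its behavior along the center direction, which \cite{BFFP} points out as a part of the theory where little is known. The first question about this behavior is whether a typical center vector grows or decays exponentially. In this article we show that for an open and dense set of maps it does, in every class of differentiability and in every dimension.

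\subsection{The center exponent}
For $*\in\{\s,\cc,\uu\}$ put
\[ J^*(x)=\bigl|\det Df|_{E^*(x)}\bigr|,\qquad \Lambda^*(f)=\int_M\log J^*\,d\mu . \]
If $\dim E^{\cc}=1$ and $f$ is ergodic, then $\Lambda^{\cc}(f)$ is the Lyapunov exponent of almost every center vector. When it is nonzero, $f$ is nonuniformly hyperbolic and Pesin's theory \cite{Pesin} applies. It vanishes for time-one maps of Anosov flows and for rotation extensions of Anosov diffeomorphisms.

Shub and Wilkinson \cite{SW} discovered that a zero center exponent can sometimes be removed by a small smooth perturbation. Baraviera and Bonatti \cite{BB} proved that it can always be removed by a $C^1$-small one. For $r\ge2$, the corresponding $C^r$ statement has to our knowledge been available only near particular models or under regularity assumptions on the bundles.

There are two difficulties. The method of \cite{BB} rotates the bundles by a definite angle inside a tiny ball, and such a perturbation is large in the $C^2$ topology. The alternative is to differentiate $\Lambda^{\cc}$ with respect to the map. But the formal derivative pairs one invariant bundle with the derivative of another, and the bundles are only H\"older continuous, with exponents that can be arbitrarily small.

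\subsection{Results}
Throughout, $M$ is closed and connected, $\mu$ is a smooth probability volume, and $r$ is an integer or $\infty$.

\begin{thmintro}[Density of nonuniform hyperbolicity]\label{t.A}
Let $2\le r\le\infty$. In the space of $C^r$ volume-preserving partially hyperbolic diffeomorphisms of $M$ with one-dimensional center, there is a $C^1$-open and $C^r$-dense set of maps that are Bernoulli and whose Lyapunov exponents are all nonzero at almost every point.
\end{thmintro}

No dynamical coherence is assumed, and nothing is assumed about the rates along the three bundles beyond partial hyperbolicity. Theorem~\ref{t.A} strengthens the conclusion of the Pugh--Shub stable ergodicity conjecture, proved for one-dimensional center in \cite{HHU}, from ergodicity to the Bernoulli property.

It is a consequence of two statements about the functions $\Lambda^*$. These hold for all \emph{area-bunched} maps (Definition~\ref{d.bunched}), and every partially hyperbolic diffeomorphism with $\dim E^{\cc}\le1$ is area-bunched.

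\begin{thmintro}[Differentiability]\label{t.B}
Let $f_t$ be a family of volume-preserving, area-bunched partially hyperbolic diffeomorphisms, of class $C^2$ in $(t,x)$. Then $\Lambda^{\s}(f_t)$, $\Lambda^{\cc}(f_t)$ and $\Lambda^{\uu}(f_t)$ are $C^1$ functions of $t$.
\end{thmintro}

We call a function $G$ of the map \emph{stationary} at $f$ if $\frac{d}{dt}\big|_{t=0}G(h_t\circ f)=0$ whenever $h_t$ is the flow of a smooth divergence-free vector field. Two functions on $M$ are \emph{cohomologous} if they differ by $p\circ f-p$ with $p$ continuous.

\begin{thmintro}[Critical points]\label{t.C}
Let $f$ be a $C^2$ volume-preserving, area-bunched partially hyperbolic diffeomorphism, and let $c_{\s},c_{\cc},c_{\uu}\in\R$. If $\sum_* c_*\Lambda^*$ is stationary at $f$, then $\sum_* c_*\log J^*$ is cohomologous to a constant.
\end{thmintro}

So a single periodic orbit whose center exponent differs from that of the volume is enough to make the derivative of $\Lambda^{\cc}$ nonzero. In dimension three this gives a statement about every conservative map. A zero center exponent is either crossed transversally or forces the model of Pujals' conjecture.

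\begin{corintro}\label{c.D}
Let $M$ be a closed $3$-manifold whose fundamental group is not virtually solvable, and let $f$ be a $C^2$ volume-preserving partially hyperbolic diffeomorphism of $M$. Then at least one of the following holds:
\begin{enumerate}[label=\rm(\roman*)]
\item $\Lambda^{\cc}(f)\neq0$, and $f$ is Bernoulli;
\item $\Lambda^{\cc}(f)=0$, and $\frac{d}{dt}\big|_{t=0}\Lambda^{\cc}(h_t\circ f)>0$ for some smooth volume-preserving flow $h_t$;
\item up to a finite lift and an iterate, $f$ is topologically conjugate to the time-one map of a topological Anosov flow.
\end{enumerate}
\end{corintro}

We do not decide whether every ergodic map with $\Lambda^{\cc}=0$ in Corollary~\ref{c.D} is Bernoulli. When $\dim E^{\cc}\ge2$ our method sees only the sum of the center exponents; see Proposition~\ref{p.periodic}.

\subsection{Remarks and references}
The second-order computation of \cite{SW} was extended to toral automorphisms by Ruelle \cite{Ruelle}, and Dolgopyat \cite{Dolgopyat} treated perturbations of time-one maps of geodesic flows. Another route to nonzero exponents is the invariance principle \cite{AV,AVW}, which gives $C^r$ results for certain symplectic maps with two-dimensional center \cite{Marin}. For the $C^1$-generic theory see \cite{ACW}, and for recent work on smooth perturbations of three-dimensional Anosov flows see \cite{TZ}.

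The closest earlier work is that of Saghin, Valenzuela-Henr\'iquez and V\'asquez \cite{SVV}. They bound the regularity of an integrated exponent from below by the sum of the regularities of the two bundles involved. For sufficiently regular bundles they compute its derivative and show that critical points are rigid, in particular for area-preserving Anosov maps. The idea of looking at critical points is theirs, and so is the expression of the derivative through a Lie derivative. What is new here is that this expression can be given a meaning with no hypothesis on the regularity of the bundles, and the way a coboundary is extracted from it.

The results from the literature that enter the proofs of Theorem~\ref{t.A} and Corollary~\ref{c.D} are stated in Appendix~\ref{a.ph}. Theorems~\ref{t.B} and~\ref{t.C} do not depend on them.

\section{Outline and discussion}\label{s.outline}

\begin{definition}\label{d.bunched}
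A diffeomorphism $f$ is \emph{partially hyperbolic} if there are a continuous invariant splitting $TM=E^{\s}\oplus E^{\cc}\oplus E^{\uu}$, with $E^{\s}$ and $E^{\uu}$ nonzero, and an $N\geq 1$, such that for all unit vectors $v^*\in E^*(x)$
\[ |Df^Nv^{\s}|<1<|Df^Nv^{\uu}|,\qquad |Df^Nv^{\s}|<|Df^Nv^{\cc}|<|Df^Nv^{\uu}| . \]
Write $E^{\cs}=E^{\s}\oplus E^{\cc}$ and $E^{\cu}=E^{\cc}\oplus E^{\uu}$. We say that $f$ is \emph{area-bunched} if, for some $N$ and at every point,
\[ \|\wtwo Df^N|_{E^{\cs}}\|\,\|(Df^N|_{E^{\uu}})^{-1}\|<1,\qquad
   \|\wtwo Df^{-N}|_{E^{\cu}}\|\,\|(Df^{-N}|_{E^{\s}})^{-1}\|<1 . \]
\end{definition}

If $\dim E^{\cc}\le1$ then $\wtwo E^{\cs}=\wtwo E^{\s}\oplus(E^{\s}\otimes E^{\cc})$, so
\[ \|\wtwo Df^N|_{E^{\cs}}\|\le C\,\|Df^N|_{E^{\s}}\|\,\|Df^N|_{E^{\cs}}\| \]
with $C$ independent of $N$. The first inequality follows for large $N$, and the second is symmetric. Thus such maps are area-bunched.

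\subsection{Setup}\label{ss.setup}
We fix a smooth Riemannian metric whose volume is $\mu$, with Levi-Civita connection $\nabla$.

\medskip\noindent
\fbox{\begin{minipage}{.96\textwidth}
\textbf{Convention:} In \S\ref{s.orbit}--\S\ref{ss.equiv}, $f$ is a $C^2$ volume-preserving diffeomorphism with a continuous invariant splitting $TM=E\oplus F$ such that, for some $N$ and at every point,
\begin{equation}\label{e.rates}
\max\bigl\{1,\ \|Df^N|_F\|,\ \|\wtwo Df^N|_F\|\bigr\}\cdot\|(Df^N|_E)^{-1}\|<\tfrac12 .
\end{equation}
We write $d=\dim M$, $k=\dim E$ and $\Lambda(f)=\int\log|\det Df|_E|\,d\mu$.
\end{minipage}}
\medskip

For an area-bunched map this applies to $f$ with $(E,F)=(E^{\uu},E^{\cs})$, and to $f^{-1}$ with $(E,F)=(E^{\s},E^{\cu})$.

The splitting is dominated, so it is H\"older continuous and persists under $C^1$-small perturbations. Plane fields near $E$ converge to $E$ exponentially fast under forward iteration, and plane fields near $F$ converge to $F$ exponentially fast under backward iteration.

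Choose $\eps>0$ so that \eqref{e.rates} still holds when $E(x)$ and $F(x)$ are replaced by subspaces $\eps$-close to them, and so that any two such subspaces are uniformly transverse. Then choose smooth plane fields $E_0$ and $F_0$ very close to $E$ and $F$. The field $f_*E_0$ is the graph of a $C^1$ bundle map $\ell\colon E_0\to F_0$, and $f^*F_0$ is the graph of some $\ell'\colon F_0\to E_0$. For $\sigma,\tau\in[0,1]$ let $E_\sigma$ and $F_\tau$ be the graphs of $\sigma\ell$ and $\tau\ell'$. Extend these paths to all $\sigma,\tau\ge0$ by
\[ E_{\sigma+1}=f_*E_\sigma,\qquad F_{\tau+1}=f^*F_\tau . \]
If $E_0$ and $F_0$ were chosen close enough to $E$ and $F$, then every $E_\sigma$ is $\eps$-close to $E$ and every $F_\tau$ is $\eps$-close to $F$.

The same $N$, $\eps$, $E_0$ and $F_0$ serve for all maps in a $C^2$-neighborhood of $f$. All constants below, including those implicit in $O(\cdot)$, are uniform over this neighborhood and independent of the point and of $\sigma,\tau$.

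Locally we represent $E_\sigma$ by a unit $k$-vector field $V_\sigma$, and $F_\tau$ by a unit decomposable $k$-form $\omega_\tau$ with kernel $F_\tau$. These are of class $C^1$ and are defined up to sign. No formula will depend on the signs, so no orientability is needed. For a $C^1$ vector field $X$ we set
\begin{equation}\label{e.I}
i_{\sigma,\tau}(X)=\frac{(\Lie_X\omega_\tau)(V_\sigma)}{\omega_\tau(V_\sigma)},\qquad
I_{\sigma,\tau}(X)=\int_M i_{\sigma,\tau}(X)\,d\mu .
\end{equation}

\subsection{Outline of the paper}

\subsubsection{Convergence}
The derivative of a finite-time approximation to $\Lambda$ is an average of the numbers $I_{n,m}(X)$, where $X$ generates the perturbation. So the main task is to show that $I_{n,m}(X)$ converges as $n,m\to\infty$. The integrand need not stay bounded, because $E_n$ oscillates faster and faster in the directions of $F$, and $F_m$ in the directions of $E$.

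We differentiate once in $\sigma$ and once in $\tau$. After adding a suitable divergence, the result contains only certain combinations of derivatives, essentially a divergence of the variation of $E_\sigma$ and a curl of the variation of $F_\tau$. These combinations are contracted by the dynamics although the full derivatives are not. The mechanism resembles the div--curl lemma of Murat and Tartar. The estimates are in \S\ref{s.orbit} and the identity is in \S\ref{s.mixed}. Theorem~\ref{t.B} follows in \S\ref{s.derivative}.

\subsubsection{The coboundary}
The limit $D(X)$ of $I_{n,m}(X)$ is defined for all vector fields, including those that do not preserve volume. On these it fails to be $f$-invariant, and the failure is the logarithm of the Jacobian along $E$, integrated against $\dv X$. At a stationary point $D$ vanishes on divergence-free fields, so it has the form $\int p\,\dv X\,d\mu$, just as the pressure arises for an incompressible fluid. In \S\ref{s.critical} we show that $p$ is continuous and solves the cohomological equation of Theorem~\ref{t.C}.

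\subsubsection{Density}
The closing lemma of Gan and Shi provides a periodic orbit, and its center exponent can be changed at will. Theorem~\ref{t.A} and Corollary~\ref{c.D} are deduced in \S\ref{s.proofA}.

\section{Plane fields along an orbit}\label{s.orbit}

\subsection{Adapted charts}
Fix $x\in M$ and $\sigma,\tau\in(0,\infty)\setminus\Z$. Choose linear isometries $\R^k\to E_\sigma(x)$ and $\R^{d-k}\to F_\tau(x)$, and compose their sum with $\exp_x$. We call the result an \emph{adapted chart} at $(x,\sigma,\tau)$. By uniform transversality, these charts are uniformly smooth. At the origin the Christoffel symbols vanish, and so does the derivative of the density of $\mu$.

The letter $u$ will denote vectors of the first factor $\R^k$, and $w$ vectors of the second factor $\R^{d-k}$. Keep the chart fixed and let the parameters vary slightly. Near the origin, $E_\sigma$ and $F_\tau$ are then the graphs of linear maps
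\[ B(z)\colon\R^k\to\R^{d-k},\qquad T(z)\colon\R^{d-k}\to\R^k . \]
Put $b=\partial_\sigma B$ and $a=\partial_\tau T$. All four are $C^1$ in $z$. At the parameters that define the chart we have $B(0)=0$ and $T(0)=0$.

Writing $\partial_v$ for the derivative in the direction $v$, we define at the origin
\begin{align*}
\delta(u)&=\tr[\,w\mapsto(\partial_wB)u\,], &
\dot\delta(u)&=\tr[\,w\mapsto(\partial_wb)u\,],\\
\Theta_1(u_1,u_2)&=(\partial_{u_1}b)u_2, &
\Theta_2(u_1,u_2)&=(\partial_{bu_1}B)u_2,
\end{align*}
and
\begin{align*}
\kappa(w)&=\tr[\,u\mapsto(\partial_uT)w\,],\\
\Gamma_1(w_1,w_2)&=(\partial_{w_1}a)w_2-(\partial_{w_2}a)w_1,\\
\Gamma_2(w_1,w_2)&=\kappa(w_1)\,aw_2-\kappa(w_2)\,aw_1 .
\end{align*}
The goal of this section is to bound all of these except $\kappa$, which may be large.

\begin{proposition}\label{p.estimates}
There are $C>0$ and $\lambda\in(0,1)$ such that, with $n=\lfloor\sigma\rfloor$ and $m=\lfloor\tau\rfloor$, one has at the origin of every adapted chart
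\[ |b|\le C\lambda^n,\qquad |\delta|\le C,\qquad |\dot\delta|+|\Theta_1|+|\Theta_2|\le C(n+1)\lambda^n, \]
\[ |a|\le C\lambda^m,\qquad |\Gamma_1|+|\Gamma_2|\le C(m+1)\lambda^m . \]
\end{proposition}

\subsection{One step}
Suppose that $\tau>1$, and write $f$ in adapted charts at $(x,\sigma,\tau)$ and $(f(x),\sigma+1,\tau-1)$. We mark the objects of the second chart with a prime. The derivative of $f$ at the origin is block diagonal, with blocks $P$ on $\R^k$ and $Q$ on $\R^{d-k}$. For a vector $v$ we write $v'=Df(0)v$.

\begin{lemma}\label{l.step}
At the origin, $b'=QbP^{-1}$, $a=P^{-1}a'Q$, and
\begin{align*}
\partial_{v'}B'&=Q(\partial_vB)P^{-1}+O(|v|), &
\partial_{v'}b'&=Q(\partial_vb)P^{-1}+O(|b||v|),\\
\partial_vT&=P^{-1}(\partial_{v'}T')Q+O(|v|), &
\partial_va&=P^{-1}(\partial_{v'}a')Q+O(|a'||v|).
\end{align*}
\end{lemma}

\begin{proof}
Write
\[ Df(z)=\begin{pmatrix}P(z)&R(z)\\S(z)&Q(z)\end{pmatrix}. \]
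The blocks have bounded $C^1$ norm, and $R(0)=0$, $S(0)=0$. The relations $E_{\sigma+1}=f_*E_\sigma$ and $F_\tau=f^*F_{\tau-1}$ read
\[ B'\circ f=(S+QB)(P+RB)^{-1},\qquad (T'\circ f)(Q+ST)=PT+R . \]
Differentiating with respect to the parameters gives
\begin{align*}
b'\circ f&=\bigl(Q-(B'\circ f)R\bigr)\,b\,(P+RB)^{-1},\\
a&=\bigl(P-(T'\circ f)S\bigr)^{-1}(a'\circ f)(Q+ST).
\end{align*}
Each of $R$, $S$, $B$, $T$, $B'\circ f$ and $T'\circ f$ vanishes at the origin, so a product of two of them vanishes there together with its derivative. Now evaluate and differentiate the four identities at $z=0$. The terms in which the derivative falls on a block of $Df$ are the stated errors.
\end{proof}

\subsection{Proof of Proposition~\ref{p.estimates}}
A trace is unchanged by conjugation, and $b'P=Qb$. So Lemma~\ref{l.step} gives
\begin{equation}\label{e.forward}
\begin{gathered}
\delta'=\delta\circ P^{-1}+O(1),\qquad \dot\delta'=\dot\delta\circ P^{-1}+O(|b|),\\
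\Theta_i'=Q\,\Theta_i(P^{-1}\cdot\,,P^{-1}\cdot)+O(|b|)\qquad(i=1,2).
\end{gathered}
\end{equation}
In the same way $\kappa=\kappa'\circ Q+O(1)$. Together with $a=P^{-1}a'Q$ and the formula for $\partial_va$, this gives
\begin{equation}\label{e.backward}
\Gamma_i=P^{-1}\Gamma_i'(Q\,\cdot\,,Q\,\cdot)+O(|a'|)\qquad(i=1,2).
\end{equation}

Consider the adapted charts at $(f^j(x),\sigma+j,\tau-j)$ for $-n\le j\le m$. Let $P_{ij}$ and $Q_{ij}$ be the blocks of $Df^{j-i}$ from the $i$-th chart to the $j$-th one, for $i\le j$. All the subspaces involved are $\eps$-close to $E$ or to $F$. Cutting the orbit into pieces of length $N$ and using \eqref{e.rates}, we get
\begin{equation}\label{e.products}
\max\bigl\{1,\ \|Q_{ij}\|,\ \|\wtwo Q_{ij}\|\bigr\}\cdot\|P_{ij}^{-1}\|\le C\lambda^{j-i},\qquad\lambda=2^{-1/N}.
\end{equation}

In the chart $j=-n$ the first parameter lies in $(0,1)$, so $b$ and the first derivatives of $B$ and $b$ are bounded there. By Lemma~\ref{l.step} and \eqref{e.products}, $|b|\le C\lambda^{n+j}$ in the $j$-th chart. Now iterate \eqref{e.forward} from $-n$ to $0$. An initial value or an error that appears in the $j$-th chart reaches the chart $j=0$ multiplied by at most $C\lambda^{-j}$. Therefore $|\delta|\le C\sum_{j=-n}^0\lambda^{-j}$, which is bounded, and
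\[ |\dot\delta|+|\Theta_1|+|\Theta_2|\le C\sum_{j=-n}^0\lambda^{-j}\lambda^{n+j}=C(n+1)\lambda^n . \]

In the chart $j=m$ the second parameter lies in $(0,1)$, so $a$ and the first derivatives of $T$ and $a$ are bounded there. Hence $|a|\le C\lambda^{m-j}$ in the $j$-th chart. Iterate \eqref{e.backward} from $m$ down to $0$. Since the $\Gamma_i$ are \emph{alternating}, a term that appears in the $j$-th chart is multiplied by at most $\|P_{0j}^{-1}\|\,\|\wtwo Q_{0j}\|\le C\lambda^j$. Therefore
\[ |\Gamma_1|+|\Gamma_2|\le C\sum_{j=0}^m\lambda^j\lambda^{m-j}=C(m+1)\lambda^m . \qed \]

\section{The mixed variation}\label{s.mixed}

\subsection{An identity}
Let $\sigma,\tau\in(0,\infty)\setminus\Z$, and let $\Pi$ be the projection onto $E_\sigma$ along $F_\tau$. The derivative of $E_\sigma$ with respect to $\sigma$ is a bundle map $\bb\colon E_\sigma\to TM/E_\sigma\cong F_\tau$. Likewise the derivative of $F_\tau$ is a bundle map $\ba\colon F_\tau\to TM/F_\tau\cong E_\sigma$. Given a $C^1$ vector field $X$, we define a $C^1$ vector field on $M$ by
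\[ Z=\tr(\ba\bb)\,\Pi X+\bb\ba\,(X-\Pi X). \]

\begin{lemma}\label{l.identity}
In an adapted chart write $X=(X_1,X_2)$ and $X(0)=(U,W)$, and let $D_{ij}$ be the derivative of $X_i$ along the $j$-th factor. Then, at the origin,
\begin{align*}
\partial_\sigma\partial_\tau i_{\sigma,\tau}(X)+\dv Z
={}&\tr(abD_{11})+\tr(ab)\tr D_{11}+\tr(ab)\,\delta(U)+\dot\delta(aW)\\
&+\tr\bigl[\,u\mapsto a\Theta_1(U,u)-a\Theta_2(u,U)\,\bigr]\\
&+\tr\bigl[\,u\mapsto\Gamma_1(bu,W)+\Gamma_2(bu,W)\,\bigr].
\end{align*}
\end{lemma}

\begin{proof}
Write $z=(z_1,z_2)$. The form $\omega_\tau$ is the wedge product of the $k$ components of $dz_1-T\,dz_2$, multiplied by a function $\rho$ that does not depend on $\sigma$. The field $E_\sigma$ is spanned by the columns of $\binom{I}{B}$. Hence
\[ i_{\sigma,\tau}(X)=X(\log|\rho|)+\tr(GH), \]
where
\[ G=(I-TB)^{-1},\qquad H=-(\partial_XT)B+D_{11}+D_{12}B-TD_{21}-TD_{22}B . \]
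At the origin $B$ and $T$ vanish. There we have $G=I$, $\partial_\sigma G=\partial_\tau G=0$ and $\partial_\sigma\partial_\tau G=ab$. We also have $H=D_{11}$ and $\partial_\sigma\partial_\tau H=-(\partial_Xa)b-aD_{22}b$. Thus
\begin{equation}\label{e.first}
\partial_\sigma\partial_\tau i_{\sigma,\tau}(X)=\tr(abD_{11})-\tr\bigl((\partial_Ua)b\bigr)-\tr\bigl((\partial_Wa)b\bigr)-\tr(aD_{22}b).
\end{equation}

To compute $\dv Z$ at the origin we may discard terms that are quadratic in $(B,T)$. Modulo such terms,
\[ \Pi X=(\hat U,B\hat U),\qquad X-\Pi X=(T\hat W,\hat W), \]
where $\hat U=X_1-TX_2$ and $\hat W=X_2-BX_1$. To the same order, $\bb$ sends $(u,Bu)$ to $(Tbu,bu)$, and $\ba$ sends $(Tw,w)$ to $(aw,Baw)$. So
\[ Z=\bigl(\tr(ab)\hat U+Tba\hat W,\ \ \tr(ab)B\hat U+ba\hat W\bigr). \]
The divergence of the first component along the first factor is
\begin{equation}\label{e.div1}
\tr\bigl((\partial_Ua)b\bigr)+\tr(a\,\partial_Ub)+\tr(ab)\bigl(\tr D_{11}-\kappa(W)\bigr)+\kappa(baW).
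\end{equation}
For the second component we use $\partial_w\hat W=D_{22}w-(\partial_wB)U$. We also use that $\tr[\,w\mapsto bLw\,]=\tr[\,u\mapsto Lbu\,]$ for every linear map $L\colon\R^{d-k}\to\R^k$. Its divergence along the second factor is then
\begin{equation}\label{e.div2}
\begin{split}
\tr(ab)\,\delta(U)+\dot\delta(aW)&+\tr\bigl[\,u\mapsto(\partial_{bu}a)W\,\bigr]\\
&+\tr(aD_{22}b)-\tr\bigl[\,u\mapsto a\Theta_2(u,U)\,\bigr].
\end{split}
\end{equation}

Add \eqref{e.first}, \eqref{e.div1} and \eqref{e.div2}. The terms $\tr((\partial_Ua)b)$ cancel, and so do the terms $\tr(aD_{22}b)$. It remains to observe that
\begin{align*}
\tr(a\,\partial_Ub)&=\tr\bigl[\,u\mapsto a\Theta_1(U,u)\,\bigr],\\
\tr\bigl[\,u\mapsto(\partial_{bu}a)W\,\bigr]-\tr\bigl((\partial_Wa)b\bigr)&=\tr\bigl[\,u\mapsto\Gamma_1(bu,W)\,\bigr],\\
\kappa(baW)-\tr(ab)\,\kappa(W)&=\tr\bigl[\,u\mapsto\Gamma_2(bu,W)\,\bigr]. \qedhere
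\end{align*}
\end{proof}

\subsection{The limit}

\begin{definition}
A linear functional $D$ on $C^1$ vector fields is \emph{tame} if
\[ D(X)=\int_M\bigl(\tr(A\,\nabla X)+\beta(X)\bigr)\,d\mu \]
for a H\"older continuous endomorphism $A$ of $TM$ and a continuous $1$-form $\beta$.
\end{definition}

\begin{proposition}\label{p.limit}
There are a tame functional $D_f$ and constants $C>0$, $\lambda_1\in(0,1)$ such that, for all integers $n,m\ge0$ and every $C^1$ vector field $X$,
\[ |I_{n,m}(X)-D_f(X)|\le C(\lambda_1^n+\lambda_1^m)\,\|X\|_{C^1}. \]
\end{proposition}

\begin{proof}
The function $I_{\sigma,\tau}$ is continuous in $(\sigma,\tau)$ and smooth on each unit square, so
\begin{equation}\label{e.split}
I_{n,m}=I_{n,0}+I_{0,m}-I_{0,0}+\int_0^n\!\!\int_0^m\partial_\sigma\partial_\tau I_{\sigma,\tau}\,d\tau\,d\sigma .
\end{equation}

The integrand of $I_{n,0}(X)$ contains no derivative of $E_n$. It is linear in $(X,\nabla X)$, and its coefficients are smooth functions of $x$ and $E_n(x)$. The same is true of $I_{0,m}(X)$, with $F_m$ in place of $E_n$, after an integration by parts:
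\[ I_{0,m}(X)=-\int_M\Bigl(\log|\omega_m(V_0)|\,\dv X+\frac{\omega_m(\Lie_XV_0)}{\omega_m(V_0)}\Bigr)\,d\mu . \]
Now $E_n\to E$ and $F_m\to F$ exponentially fast, and the limits are H\"older continuous. So $I_{n,0}$ and $I_{0,m}$ converge exponentially fast to tame functionals.

For the last term of \eqref{e.split}, Lemma~\ref{l.identity} says that
\[ \partial_\sigma\partial_\tau i_{\sigma,\tau}(X)+\dv Z=\tr(A_{\sigma,\tau}\nabla X)+\beta_{\sigma,\tau}(X),
\qquad A_{\sigma,\tau}=\ba\bb\,\Pi+\tr(\ba\bb)\,\Pi, \]
where $\beta_{\sigma,\tau}$ is a $1$-form. This form is continuous, because all the other terms of the identity are. Every term on the right-hand side in Lemma~\ref{l.identity} is a product of one of $b,\dot\delta,\Theta_1,\Theta_2$ and one of $a,\Gamma_1,\Gamma_2$, possibly multiplied by $\delta$. So Proposition~\ref{p.estimates} yields
\[ \|A_{\sigma,\tau}\|_{C^0}\le C\lambda^{\sigma+\tau},\qquad
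   \|\beta_{\sigma,\tau}\|_{C^0}\le C(1+\sigma)(1+\tau)\lambda^{\sigma+\tau}. \]
Since $\int\dv Z\,d\mu=0$, the double integral in \eqref{e.split} converges exponentially fast. The coefficients of its limit are the integrals of $A_{\sigma,\tau}$ and $\beta_{\sigma,\tau}$ over $[0,\infty)^2$, and these are continuous.

It remains to see that the first coefficient is H\"older. By Lemma~\ref{l.step}, each iterate increases the derivatives of $B$, $b$, $T$ and $a$ by at most a bounded factor and a bounded additive term. Hence $\|A_{\sigma,\tau}\|_{C^1}\le CK^{\sigma+\tau}$ for some $K$. Choose $\theta\in(0,1)$ with $\lambda^{1-\theta}K^\theta<1$. By interpolation, the $\theta$-H\"older norm of $A_{\sigma,\tau}$ is at most $C(\lambda^{1-\theta}K^\theta)^{\sigma+\tau}$, which is integrable.
\end{proof}

\section{Differentiating the exponents}\label{s.derivative}

\subsection{The derivative of $\Lambda$}
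The \emph{generator} of a family $f_t$ is the vector field $X_t=(\partial_tf_t)\circ f_t^{-1}$. If the family is $C^2$ and preserves $\mu$, then $X_t$ is $C^1$ and divergence-free.

\begin{proposition}\label{p.derivative}
Let $f_t$ be a $C^2$ family of volume-preserving diffeomorphisms with $f_0=f$. Then $\Lambda(f_t)$ is $C^1$ for $t$ near $0$, with derivative $D_{f_t}(X_t)$.
\end{proposition}

\begin{proof}
For $l\ge1$ set
\[ L_l(t)=\int_M\log\bigl|\bigl((f_t^l)^*\omega_0\bigr)(V_0)\bigr|\,d\mu . \]
The kernel of $(f_t^l)^*\omega_0$ is $F_l$, which is uniformly transverse to both $E_0$ and $E$. So the quantity inside the logarithm is uniformly comparable to $|\det Df_t^l|_E|$. It follows that $L_l(t)/l\to\Lambda(f_t)$.

For any $C^1$ form $\alpha$ we have $\partial_t(f_t^*\alpha)=f_t^*\Lie_{X_t}\alpha$. By the Leibniz rule,
\[ \partial_t\,(f_t^l)^*\omega_0=\sum_{n=1}^l(f_t^n)^*\,\Lie_{X_t}\,(f_t^{l-n})^*\omega_0 . \]
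Differentiate $L_l$ and change variables by $f_t^n$ in the $n$-th term. The form $(f_t^{l-n})^*\omega_0$ equals $\pm\rho\,\omega_{l-n}$ for a positive $C^1$ function $\rho$. This factor contributes $\int X_t(\log\rho)\,d\mu$, which is zero because $X_t$ is divergence-free. Thus
\[ L_l'(t)=\sum_{n=1}^l I_{n,l-n}(X_t), \]
where $I$ is computed for the map $f_t$.

By Proposition~\ref{p.limit}, $|L_l'(t)/l-D_{f_t}(X_t)|\le C/l$ uniformly for $t$ near $0$. So the $C^1$ functions $L_l/l$ converge, and their derivatives converge uniformly. The proposition follows.
\end{proof}

\subsection{Equivariance}\label{ss.equiv}

\begin{lemma}\label{l.equiv}
There is a continuous function $\varphi$, cohomologous to $\log|\det Df|_E|$, such that for every $C^1$ vector field $X$
\[ D_f(f_*X)=D_f(X)-\int_M\varphi\,\dv X\,d\mu . \]
\end{lemma}

\begin{proof}
Write $f^*\omega_m=\pm\rho_m\,\omega_{m+1}$, where $\rho_m=|f^*\omega_m|$ is $C^1$. The field $f_*X$ is $C^1$, and changing variables by $f$ in \eqref{e.I} gives
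\begin{align*}
I_{n+1,m}(f_*X)&=I_{n,m+1}(X)+\int_M X(\log\rho_m)\,d\mu\\
&=I_{n,m+1}(X)-\int_M\log\rho_m\,\dv X\,d\mu .
\end{align*}
Let $V$ and $\omega$ be the unit $k$-vector and $k$-form that represent $E$ and $F$. Then $\log\rho_m$ converges uniformly to $\varphi=\log|f^*\omega|$, and the formula follows on letting $n,m\to\infty$. Evaluating $f^*\omega$ on $V$ shows that
\[ \varphi=\log|\det Df|_E|+q\circ f-q,\qquad q=\log|\omega(V)| . \qedhere \]
\end{proof}

\subsection{Proof of Theorem~\ref{t.B}}
Let $f$ be a $C^2$ volume-preserving, area-bunched partially hyperbolic diffeomorphism. Let $D^{\uu}$ be the functional $D_f$ for the splitting $E^{\uu}\oplus E^{\cs}$. Let $D^{\s}$ be the functional $D_{f^{-1}}$ for the splitting $E^{\s}\oplus E^{\cu}$. Put $D^{\cc}=-D^{\s}-D^{\uu}$. The next statement contains Theorem~\ref{t.B}.

\begin{proposition}\label{p.three}
For each $*\in\{\s,\cc,\uu\}$ the functional $D^*$ is tame and has the following properties.
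\begin{enumerate}[label=\rm(\arabic*)]
\item If $f_t$ is a $C^2$ volume-preserving family with $f_0=f$, then $\Lambda^*(f_t)$ is $C^1$ near $t=0$, and its derivative at $0$ is $D^*(X_0)$.
\item There is a continuous function $\varphi^*$, cohomologous to $\log J^*$, such that $D^*(f_*X)=D^*(X)-\int\varphi^*\dv X\,d\mu$ for all $C^1$ vector fields $X$.
\end{enumerate}
\end{proposition}

\begin{proof}
Tameness is Proposition~\ref{p.limit}. For $*=\uu$, the two properties are Proposition~\ref{p.derivative} and Lemma~\ref{l.equiv}.

For $*=\s$, apply Lemma~\ref{l.equiv} to $f^{-1}$ and to the vector field $f_*X$. It provides a function $\varphi$, cohomologous to $-\log J^{\s}\circ f^{-1}$, such that
\[ D^{\s}(X)=D^{\s}(f_*X)-\int_M(\varphi\circ f)\,\dv X\,d\mu . \]
This is (2), with $\varphi^{\s}=-\varphi\circ f$. Next, $\Lambda^{\s}(f_t)=-\Lambda(f_t^{-1})$, and the generator of the family $f_t^{-1}$ is $-(f_t^{-1})_*X_t$. By Proposition~\ref{p.derivative}, $\Lambda^{\s}(f_t)$ is $C^1$, with derivative $D^{\s}((f^{-1})_*X_0)$ at $0$. This equals $D^{\s}(X_0)$ by (2), because $X_0$ is divergence-free.

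Finally, since $f$ preserves $\mu$, the sum $\log J^{\s}+\log J^{\cc}+\log J^{\uu}$ is cohomologous to zero. Hence $\Lambda^{\cc}=-\Lambda^{\s}-\Lambda^{\uu}$, and the case $*=\cc$ follows with $\varphi^{\cc}=-\varphi^{\s}-\varphi^{\uu}$.
\end{proof}

\section{Critical points}\label{s.critical}

\begin{lemma}\label{l.pressure}
Let $D$ be a tame functional that vanishes on smooth divergence-free vector fields. Then there is a continuous function $p$ such that $D(X)=\int p\,\dv X\,d\mu$ for every $C^1$ vector field $X$.
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the Green operator, which inverts $\dv\operatorname{grad}$ on functions of mean zero and vanishes on constants. Given a smooth $X$, put $\psi=\dv X$. The field $X-\operatorname{grad}\mathcal G\psi$ is smooth and divergence-free, so
\[ D(X)=\int_M\bigl(\tr(A\,\nabla\operatorname{grad}\mathcal G\psi)+\beta(\operatorname{grad}\mathcal G\psi)\bigr)\,d\mu . \]
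The maps $\nabla\operatorname{grad}\mathcal G$ and $\operatorname{grad}\mathcal G$ are classical pseudodifferential operators of orders $0$ and $-1$, and so are their adjoints. Thus $D(X)=\int p\,\psi\,d\mu$, where $p$ is the sum of the images of $A$ and $\beta$ under these adjoints.

For $0<\theta<1$, operators of order $0$ preserve the H\"older space $C^\theta$, and operators of order $-1$ send bounded sections into $C^\theta$ \cite[Chapter~13, \S8]{Taylor}. Since $A$ is H\"older continuous, so is $p$. The formula extends to $C^1$ vector fields by density.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.C}]
Put $D=\sum_*c_*D^*$ and $\varphi=\sum_*c_*\varphi^*$. If $h_t$ is the flow of a smooth divergence-free field $X$, then $h_t\circ f$ is a $C^2$ family with generator $X$. So the hypothesis and Proposition~\ref{p.three}(1) say that $D$ vanishes on all such fields. Let $p$ be given by Lemma~\ref{l.pressure}.

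For any smooth vector field $X$ we have $\dv(f_*X)=(\dv X)\circ f^{-1}$, and therefore $D(f_*X)=\int(p\circ f)\dv X\,d\mu$. Proposition~\ref{p.three}(2) now reads
\[ \int_M(p\circ f-p+\varphi)\,\dv X\,d\mu=0 . \]
Every smooth function of mean zero is a divergence. Hence the continuous function $p\circ f-p+\varphi$ is constant. Since $\varphi$ is cohomologous to $\sum_*c_*\log J^*$, this proves the theorem.
\end{proof}

\section{Proof of Theorem~\ref{t.A}}\label{s.proofA}

The perturbation argument works for a center of any dimension, once there is a periodic point.

\begin{proposition}\label{p.periodic}
Let $2\le r\le\infty$. Let $f$ be a $C^r$ volume-preserving, area-bunched partially hyperbolic diffeomorphism with $E^{\cc}\neq0$ and with a periodic point. Then $f$ is a $C^r$-limit of volume-preserving diffeomorphisms with $\Lambda^{\cc}\neq0$.
\end{proposition}

\begin{proof}
Let $q$ be a periodic point of period $l$. Choose a traceless endomorphism $L$ of $T_qM$ that preserves the three bundles and has trace $1$ on $E^{\cc}(q)$.

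There is a smooth divergence-free field $Y$ with $Y(q)=0$ and $DY(q)=L$, whose support contains no other point of the orbit of $q$. Indeed, take coordinates centered at $q$ in which $\mu$ is Lebesgue measure. The contraction of the volume form with the linear field $z\mapsto Lz$ is closed, and we cut off one of its primitives.

Let $g_t$ be the flow of $Y$. The map $g_t\circ f$ has the same periodic orbit, and the derivative of its $l$-th iterate at $q$ is $e^{tL}Df^l(q)$. This derivative preserves the three subspaces $E^*(q)$, so for small $t$ they form the partially hyperbolic splitting of $g_t\circ f$ at $q$. The center Jacobian along the orbit has been multiplied by $e^t$. Area-bunching is an open condition, so after an arbitrarily $C^r$-small perturbation we may assume that
\begin{equation}\label{e.periodic}
\sum_{j=0}^{l-1}\log J^{\cc}(f^j(q))\neq0 .
\end{equation}

If now $\Lambda^{\cc}(f)\neq0$ we are done, so suppose that $\Lambda^{\cc}(f)=0$. If $\log J^{\cc}$ were cohomologous to a constant, that constant would be $\Lambda^{\cc}(f)=0$, contradicting \eqref{e.periodic}. By Theorem~\ref{t.C}, $\Lambda^{\cc}$ is not stationary at $f$. So there is a smooth volume-preserving flow $h_t$ such that $\Lambda^{\cc}(h_t\circ f)$ has nonzero derivative at $t=0$. For small $t\neq0$ the maps $h_t\circ f$ have $\Lambda^{\cc}\ne0$, and they converge to $f$ in the $C^r$ topology as $t\to0$.
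\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.A}]
Let $\mathcal N$ be the set of maps in the given space that are accessible and satisfy $\Lambda^{\cc}\neq0$. The center bundle depends continuously on the map in the $C^1$ topology, and hence so does $\Lambda^{\cc}$. With Theorem~\ref{t.HHU}, this shows that $\mathcal N$ is $C^1$-open.

To see that it is dense, let $\mathcal U$ be a nonempty $C^r$-open set. By Theorem~\ref{t.HHU} we can shrink $\mathcal U$ so that it consists of accessible maps. By Theorem~\ref{t.GS} it contains a map with a periodic point. That map is area-bunched because its center is one-dimensional, so Proposition~\ref{p.periodic} shows that $\mathcal U$ meets $\mathcal N$.

Finally, let $f\in\mathcal N$. By Theorem~\ref{t.HHU} it has the Kolmogorov property, and in particular it is ergodic. Its center exponent is therefore equal to $\Lambda^{\cc}(f)\neq0$ almost everywhere. The other exponents are nonzero by partial hyperbolicity. By Theorem~\ref{t.Pesin}, $f$ is Bernoulli.
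\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.D}]
By Theorem~\ref{t.FP}, $f$ has the Kolmogorov property, and so it is transitive. If $\Lambda^{\cc}(f)\neq0$, then (i) holds by Theorem~\ref{t.Pesin}. If $\Lambda^{\cc}(f)=0$ and $\Lambda^{\cc}$ is not stationary at $f$, then (ii) holds, after reversing the flow if necessary.

In the remaining case Theorem~\ref{t.C} gives $\log J^{\cc}=p\circ f-p$ with $p$ continuous. Then $\|Df^n|_{E^{\cc}}\|$ is bounded independently of $n\in\Z$, and Theorem~\ref{t.BZ} applies. A circle bundle over the torus has solvable fundamental group, so (iii) holds.
\end{proof}

\appendix

\section{On partial hyperbolicity}\label{a.ph}

A partially hyperbolic diffeomorphism is \emph{accessible} if any two points are joined by a path made of finitely many arcs, each contained in a stable or an unstable leaf.

\begin{theorem}[\cite{HHU}, with \cite{Didier,BW}]\label{t.HHU}
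Let $2\le r\le\infty$. Among $C^r$ volume-preserving partially hyperbolic diffeomorphisms with one-dimensional center, the accessible ones form a $C^1$-open and $C^r$-dense set, and each of them has the Kolmogorov property.
\end{theorem}

\begin{theorem}[Gan--Shi \cite{GS}]\label{t.GS}
Let $2\le r\le\infty$. Among $C^r$ volume-preserving partially hyperbolic diffeomorphisms with one-dimensional center, those that have a periodic point are $C^r$-dense.
\end{theorem}

This is a weak form of their conservative closing lemma, which shows that the periodic points of a $C^r$-generic such map are dense in $M$.

\begin{theorem}[Pesin \cite{Pesin}]\label{t.Pesin}
A $C^2$ volume-preserving diffeomorphism with the Kolmogorov property, whose Lyapunov exponents are nonzero almost everywhere, is Bernoulli.
\end{theorem}

The last two results are used only for Corollary~\ref{c.D}.

\begin{theorem}[Fenley--Potrie {\cite[Corollary~1.1]{FP}}]\label{t.FP}
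A $C^2$ volume-preserving partially hyperbolic diffeomorphism of a closed $3$-manifold whose fundamental group is not virtually solvable is accessible and has the Kolmogorov property.
\end{theorem}

\begin{theorem}[Bonatti--Zhang \cite{BZ}]\label{t.BZ}
Let $f$ be a transitive partially hyperbolic diffeomorphism of a closed $3$-manifold such that $\sup_{n\in\Z}\|Df^n|_{E^{\cc}}\|<\infty$. Up to finite lifts and iterates, $f$ is topologically conjugate either to an extension of a hyperbolic automorphism of the $2$-torus by circle rotations, or to the time-one map of a topological Anosov flow.
\end{theorem}

\end{document}
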